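# Kac's program for hard spheres with optimal rates, uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$-particle marginals of Kac's hard-sphere process stay within $Ck^2/N$ of the tensorized Boltzmann solution, in total variation and uniformly in time. The empirical measure stays within $CN^{-1/3}$ in Wasserstein distance, and the $n$-particle cumulants are $O(N^{1-n})$. All three rates are optimal. This answers, for hard spheres, the question of Mischler and Mouhot on the optimal rate of propagation of chaos. We also show that the process generates chaos exponentially fast from arbitrary initial data. The method extends the cumulant hierarchy of Lukkarinen and Vuoksenmaa to unbounded collision rates.

## 1. Introduction

### 1.1 The model

Consider $N$ particles with velocities in $\mathbb R^3$. Each pair, with velocities $v,w$, collides at rate $|v-w|/N$ and leaves with velocities
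$$v'=\tfrac12(v+w)+\tfrac12|v-w|\sigma,\qquad w'=v+w-v',$$
where $\sigma$ has the uniform law $d\sigma$ on $S^2$. The initial law is always exchangeable. Let $\mu^N_t=\frac1N\sum_i\delta_{v_i(t)}$, and let $F^N_k(t)$ be the law of $(v_1(t),\dots,v_k(t))$. The cumulants are
$$G^N_n(t)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{B\in\pi}F^N_{|B|}(t).$$
Here $\pi$ runs over the partitions of $[n]=\{1,\dots,n\}$, and each factor acts on the variables in $B$.

Put $\xi=\delta_{v'}+\delta_{w'}-\delta_v-\delta_w$. The Boltzmann equation is $\partial_tf_t=Q(f_t,f_t)$, where
$$Q(g,h)=\frac12\iiint |v-w|\,\xi\;d\sigma\,g(dv)\,h(dw).$$
We write $f_t=S_tf_0$ for its solution conserving mass, momentum and energy. Let $M$ be the standard Gaussian law, and $\lambda_*>0$ the spectral gap of the equation linearized at $M$.

For a signed measure $h$ on $(\mathbb R^3)^k$, let
$$\|h\|_q=\int\prod_i\langle v_i\rangle^q\,d|h|,\qquad \langle v\rangle=(1+|v|^2)^{1/2}.$$
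Thus $\|\cdot\|_0$ is the total variation norm. Let $\mathcal M$ be the space of measures with all these norms finite, and $\mathcal P$ the set of probability measures on $\mathbb R^3$ in $\mathcal M$. The distance
$$W(\mu,\nu)=\sup\{(\mu-\nu)(\phi):\ |\phi|,|\nabla\phi|\le\langle v\rangle^2\}$$
dominates the Wasserstein distance $W_1$ and is equivalent to the one used in [No, He].

Set $\zeta(v)=(v,|v|^2-3)\in\mathbb R^4$. The Boltzmann sphere $\mathbb S_N=\{\sum_i\zeta(v_i)=0\}$ is invariant, and its uniform law $\gamma^N$ is stationary.

### 1.2 Previous results

Kac [Ka] asked for propagation of chaos for hard spheres, and for relaxation estimates independent of $N$. Sznitman [Sz] proved propagation of chaos without a rate. The main quantitative results are the following.

- Mischler and Mouhot [MM] proved the first bound uniform in time. It has order $(\log N)^{-c}$ in $W_1$, for data conditioned on $\mathbb S_N$. They list the optimal rate as an open question.
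- Norris [No] obtained the rate $N^{-1/3}$ for $W(\mu_t^N,f_t)$, in probability, on bounded time intervals. See [Ko, LXZ] for other finite-time results.
- Heydecker [He, Theorem 1.1] proved the best uniform bound I know of. Under high moment assumptions,
$$\sup_t\|W(\mu^N_t,f_t)\|_{L^2}\le C_\varepsilon\big(N^{\varepsilon-1/3}+W(\mu_0^N,f_0)^{c}\big)$$
for some $c\in(0,1)$. He deduced polynomial rates for marginals tested against products of Lipschitz functions.

For bounded collision rates and bounded times, Graham and Méléard [GM] proved the rate $k^2/N$ in total variation, and Paul, Pulvirenti and Simonella [PPS] estimated higher correlations. For interacting diffusions, uniform weak errors, cumulant bounds and creation of chaos were obtained in [DT, BD, BDM]. Lukkarinen and Vuoksenmaa [LV] proved generation of chaos for the energy cumulants of Kac's one-dimensional model with constant collision rate.

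### 1.3 New results

Let $f_0\in\mathcal P$ satisfy $f_0(\zeta)=0$. We consider three kinds of initial law.

- **(I)** Independent data $f_0^{\otimes N}$.
- **(D)** A fixed configuration in $\mathbb S_N$, randomly ordered. Here $f_0=\mu_0^N$.
- **(K)** Kac's data: $f_0^{\otimes N}$ conditioned on $\mathbb S_N$, where $f_0$ has a density in $L^2$ and $N\ge N_0(f_0)$.

**Theorem 1 (propagation of chaos).** In all three cases, for $1\le k\le N$,
$$\sup_{t\ge0}\|F^N_k(t)-f_t^{\otimes k}\|_0\le C\frac{k^2}N,\qquad \sup_{t\ge0}\|W(\mu^N_t,f_t)\|_{L^2}\le CN^{-1/3}.$$
In cases (I) and (D), one can take $C=C_0\|f_0\|_p$ with absolute constants $C_0,p$. In case (K), $C$ depends only on $f_0$.

**Theorem 2 (size of chaos).** For all $n,q$ there are $C,p$ such that, in cases (I) and (D), for $N\ge n$,
$$\sup_{t\ge0}\|G^N_n(t)\|_q\le C\|f_0\|_p\,N^{1-n}.$$

**Theorem 3 (generation of chaos and relaxation).** Let $0<\lambda<\lambda_*$. For every exchangeable initial law on $\mathbb S_N$, all $t\ge0$, all $n,k\le N$ and every integer $r\ge0$:

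(a) $\|G^N_n(t)\|_0\le C_{n,\lambda}\,(N^{1-n}+e^{-n\lambda t})$;

(b) $\|F^N_k(t)-M^{\otimes k}\|_0\le C\,(ke^{-\lambda_*t}+k^2/N)$;

(c) $\|F^N_k(t)-\gamma^N_k\|_0\le C_{k,r,\lambda}\,(e^{-\lambda t}+N^{-r})$, where $\gamma_k^N$ is the $k$-particle marginal of $\gamma^N$.

The constants depend neither on $N$ nor on the initial law.

Section 6 shows that the rates $k^2/N$, $N^{-1/3}$ and $N^{1-n}$ cannot be improved in general. I have not optimized the moment index $p$, so the results of [He] for data with few moments are not superseded.

### 1.4 Method

The key idea of [LV] is that the cumulant hierarchy is triangular up to small terms, and that its linear part is exponentially stable once the conservation laws are used. Bounds uniform in time then follow by induction.

For hard spheres, polynomial observables do not give a closed hierarchy. We restore the triangular structure by taking cumulants of smooth functionals of $\mu^N_t$, transported along the Boltzmann flow. Transporting a single functional is the idea of [Gr, Ko, MM]. We need exponential stability of all derivatives of the flow, with constants polynomial in the moments of the data. Section 3 deduces this from convergence to equilibrium alone.

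## 2. Preliminaries

The constants $C,p$ change from line to line. They may depend on $\lambda$ and on fixed indices, but never on $N$ or $t$. Products of moments are absorbed by enlarging $p$, since $\|\mu\|_p\|\mu\|_{p'}\le\|\mu\|_{p+p'}$ on $\mathcal P$. We write $\Lambda_p=\mathbb E\|\mu^N_0\|_p=\|F_1^N(0)\|_p$. Integrals and expectations of measures are taken setwise.

Call $h$ *neutral* if $h(1)=0$ and $h(\zeta)=0$. The operator $Q$ is symmetric, has neutral values, and satisfies $\|Q(g,h)\|_q\le C\|g\|_{q+1}\|h\|_{q+1}$.

We use two published facts about the Boltzmann equation.

**(B1)** For $\mu\in\mathcal P$ the conservative solution $S_t\mu$ exists and is unique, and its moments are locally bounded in $t\ge0$ ([LM, §1.3], [No, Theorem 10.1]). By the equation, it is $C^1$ in $\mathcal M$.

**(B2)** Let $M_\mu$ be the Maxwellian with the same mean and temperature $\Theta>0$ as $\mu$. Then
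$$\|S_t\mu-M_\mu\|_2\le Ce^{-\lambda_*\sqrt\Theta\,t},$$
where $C$ is a locally bounded function of the mean and of $\Theta$ only [LM, §1.6].

### 2.1 Moments

The next estimates are of the classical Povzner type; compare [MM, No, He].

**Lemma 4.** Let $q\ge3$. Let $Y(t)$ be either $\|S_t\mu\|_q$ or $\mathbb E[\|\mu^N_t\|_q\mid\mu^N_0=\mu]$. Then $Y(t)\le C\|\mu\|_q$. If $\|\mu\|_2\le5$, then also $Y(t)\le C$ for $t\ge1$, and
$$\int_0^t\|S_s\mu\|_3\,ds\le C(t+\log\|\mu\|_3).\tag{1}$$

*Proof.* Let $x\ge y$ be the numbers $\langle v\rangle,\langle w\rangle$ in decreasing order. Then $\langle v'\rangle^2$ and $\langle w'\rangle^2$ equal $\frac12(x^2+y^2)(1\pm cz)$, with $c\in[0,1]$ and $z$ uniform on $[-1,1]$. By convexity,
$$\int(\langle v'\rangle^q+\langle w'\rangle^q)\,d\sigma\le\tfrac4{q+2}(x^2+y^2)^{q/2}\le\tfrac45x^q+Cx^{q-2}y^2.$$
Since $x-y\le|v-w|\le2x$, every $\nu\in\mathcal P$ satisfies
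$$Q(\nu,\nu)(\langle\cdot\rangle^q)\le-\tfrac1{10}\|\nu\|_{q+1}+C\|\nu\|_1\|\nu\|_q.\tag{2}$$
The left side is the drift of $\|\nu\|_q$ for both evolutions. Jensen's inequality and energy conservation give
$$Y'\le-\tfrac1{10}Y^{1+1/q}+C\|\mu\|_2^{1/2}Y,$$
which yields both bounds on $Y$.

Finally, (2) and $\|\nu\|_3^2\le\|\nu\|_2\|\nu\|_4$ give $\frac d{dt}\log\|S_t\mu\|_3\le C-\frac1{50}\|S_t\mu\|_3$. Integrating proves (1). ∎

### 2.2 Tame functionals

A map $U:\mathcal P\to\mathcal M$ is *smooth* if there are maps $D^jU(\mu)[h_1,\dots,h_j]$, symmetric and multilinear in measures $h_i\in\mathcal M$ of mass zero, with $D^0U=U$ and the following two properties.

- Along each segment $\mu_\theta=\mu+\theta(\nu-\mu)$ in $\mathcal P$, and in every norm,
$$\partial_\theta D^jU(\mu_\theta)[h_1,\dots,h_j]=D^{j+1}U(\mu_\theta)[h_1,\dots,h_j,\nu-\mu].$$
- $D^jU(\mu)[h_1,\dots,h_j]$ is the integral against $h_1\otimes\dots\otimes h_j$ of the kernel $D^jU(\mu)[\delta_{x_1}-\delta_0,\dots,\delta_{x_j}-\delta_0]$, which is jointly measurable in $(\mu,x)$.

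The second property lets us exchange derivatives with setwise integrals.

A family of smooth maps is *tame* if for all $j,q$ there are $C,p$, common to the family, such that
$$\|D^jU(\mu)[h_1,\dots,h_j]\|_q\le C\|\mu\|_p\prod_i\|h_i\|_p.$$
Taylor's formula holds along segments. By the Leibniz and chain rules, tameness is preserved by tensor products, by averaging over a parameter, and by composition with tame $\mathcal P$-valued maps. Constants below may depend on a tame family, but not on the member.

## 3. All derivatives of the flow relax exponentially

Fix $0<\lambda<\alpha<\beta<\lambda_*$. Choose $\delta\in(0,1)$ so small that $\inf\lambda_*\sqrt\Theta>\beta$ on the convex set
$$\mathcal P_\delta=\{\mu\in\mathcal P:|\mu(\zeta)|<\delta\}.$$
Interpolating between (B2) and Lemma 4 gives, for each $q$,
$$\|S_t\mu-M_\mu\|_q\le C\|\mu\|_p\,e^{-\beta t},\qquad\mu\in\mathcal P_\delta.\tag{3}$$

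**Lemma 5.** Let $f_t\in\mathcal P$ and $g_t\in\mathcal M$ be continuous in every norm. For each $h_0\in\mathcal M$, the equation
$$\partial_th_t=2Q(f_t,h_t)+g_t\tag{4}$$
has a unique $C^1$ solution in $\mathcal M$. For $q\ge2$ and almost every $t$,
$$\tfrac d{dt}\|h_t\|_q\le C\|f_t\|_{q+1}\|h_t\|_{q-1}+\|g_t\|_q.\tag{5}$$

*Proof.* A $C^1$ path has densities with respect to a single finite measure, so the $L^1$ chain rule applies. Let $v$ be the variable of $h_t$. The term $-\delta_v$ in $\xi$ multiplies $h_t$ by a nonpositive function. Hence
$$\tfrac d{dt}\|h_t\|_q\le\iiint|v-w|\big(\langle v'\rangle^q+\langle w'\rangle^q+\langle w\rangle^q-\langle v\rangle^q\big)d\sigma\,|h_t|(dv)f_t(dw)+\|g_t\|_q.$$
We have $\langle v'\rangle^q+\langle w'\rangle^q\le(\langle v\rangle^2+\langle w\rangle^2)^{q/2}$, so the bracket is at most $C\langle v\rangle^{q-2}\langle w\rangle^q$. Also $|v-w|\le\langle v\rangle\langle w\rangle$. This proves (5), and uniqueness follows.

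For existence, replace $|v-w|$ by $|v-w|\wedge R$. The truncated equation is solved by its Dyson series and satisfies (5) uniformly in $R$. Truncation changes $Q(f,h)$ by at most $CR^{-1}\|f\|_{q+2}\|h\|_{q+2}$ in $\|\cdot\|_q$. By (5), the truncated solutions are Cauchy in every norm, locally uniformly in time. Their limit solves (4). ∎

Let $T^\mu_th_0$ solve (4) with $f_t=S_t\mu$ and $g=0$. Apply (5) with $q=2$ together with (1), and then induct on the integer $q$. This gives an absolute constant $\omega_0>0$ such that
$$\|T^\mu_th\|_q\le C\|\mu\|_p\,e^{\omega_0t}\|h\|_q,\qquad \mu\in\mathcal P_\delta,\ q\ge2.\tag{6}$$

**Smoothness of $S_t$.** Given directions $h_1,h_2,\dots$, set $f^\emptyset_t=S_t\mu$. For finite nonempty index sets $I$, define $f^I$ recursively by
$$\partial_tf^I=\sum_{A\subset I}Q(f^A,f^{I\setminus A}),\qquad f^{\{i\}}_0=h_i,\qquad f^I_0=0\ \ (|I|\ge2).\tag{7}$$
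Each equation has the form (4). We claim that $D^jS_t(\mu)[h_1,\dots,h_j]=f^{[j]}_t$.

The difference of two Boltzmann solutions solves (4), with $f$ their average and $g=0$. Thus $f^\emptyset$ is Lipschitz in $\theta$ along a segment $\mu_\theta$, in every norm and locally uniformly in time. By induction and (5), so is each $f^I$. Take $I\subset[j]$ and $h_{j+1}=\nu-\mu$. Again by induction on $|I|$, the remainder
$$f^I(\theta')-f^I(\theta)-(\theta'-\theta)f^{I\cup\{j+1\}}(\theta)$$
solves (4) with zero data and source $O(|\theta'-\theta|^2)$. It is therefore $O(|\theta'-\theta|^2)$, which proves the claim.

The kernel property and measurability are inherited from the truncated Dyson series, and from the Picard iteration for the truncated Boltzmann equation.

Since $\partial_tS_t\mu$ solves the linearized equation, we also have
$$\partial_tS_t\mu=DS_t(\mu)[Q(\mu,\mu)].\tag{8}$$

**Lemma 6.** For every $\omega>-\beta$ and every $q$ there are $C,p$ such that
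$$\|T^\mu_th\|_q\le C\|\mu\|_p\,e^{\omega t}\|h\|_p\qquad\text{for }\mu\in\mathcal P_\delta\text{ and neutral }h.$$

*Proof.* Call $\omega$ admissible if this holds for all $q$. By (6), $\omega_0$ is admissible. Let $\omega>-\beta$ be admissible and nonzero, and set $\bar\omega=\max(\omega,2\omega)$. By (7),
$$D^2S_t(\mu)[h,h]=2\int_0^tT^{S_s\mu}_{t-s}\,Q(T^\mu_sh,T^\mu_sh)\,ds.$$
Since $Q$ has neutral values, Lemma 4 gives, for neutral $h$,
$$\|D^2S_t(\mu)[h,h]\|_q\le C\|\mu\|_p\,e^{\bar\omega t}\|h\|_p^2.$$

Let $\nu\in\mathcal P$ satisfy $\nu(\zeta)=\mu(\zeta)$. All points of the segment from $\mu$ to $\nu$ have the same Maxwellian. Taylor's formula and (3) give, for $0<\theta\le1$,
$$\theta\,\|T^\mu_t(\nu-\mu)\|_q\le C(\|\mu\|_p+\|\nu\|_p)\big(e^{-\beta t}+\theta^2e^{\bar\omega t}\big).$$
Choosing $\theta=e^{-(\beta+\bar\omega)t/2}$ yields
$$\|T^\mu_t(\nu-\mu)\|_q\le C(\|\mu\|_p+\|\nu\|_p)\,e^{(\bar\omega-\beta)t/2}.\tag{9}$$

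Now let $h$ be neutral with $\|h\|_p=1$, where $p\ge2$ is the index in (9). Its positive and negative parts $h^\pm$ have equal mass, momentum and energy. For a small $c>0$, independent of $\mu$ and $h$, the mass and temperature of $\mu-ch^+$ are bounded away from zero. Let $M'$ be the Maxwellian with the same mass, momentum and energy as $\mu-ch^+$.

The measures $\nu^\pm=M'+ch^\pm$ lie in $\mathcal P$ and satisfy $\nu^\pm(\zeta)=\mu(\zeta)$ and $\|\nu^\pm\|_p\le C$. Since $ch=(\nu^+-\mu)-(\nu^--\mu)$, (9) shows that $(\bar\omega-\beta)/2$ is admissible.

This new exponent is $\omega-\beta/2$ if $\omega>0$, and the midpoint of $\omega$ and $-\beta$ if $\omega<0$. Any number larger than an admissible one is admissible. Iterating, we reach every $\omega>-\beta$. ∎

**Proposition 7.** The maps $\mu\mapsto e^{\alpha t}(S_t\mu-M_\mu)$, $t\ge0$, form a tame family on $\mathcal P_\delta$.

*Proof.* The map $\mu\mapsto M_\mu$ is tame, since it is a Gaussian depending smoothly on $\mu(\zeta)$. Let $M^I$ denote its derivatives and put $R^I=f^I-M^I$. Each $R^I$ is neutral, whatever the directions $h_i$. Subtracting the derivatives of $Q(M_\mu,M_\mu)=0$ from (7) gives, for $I\ne\emptyset$,
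$$\partial_tR^I=2Q(f^\emptyset,R^I)+2Q(R^\emptyset,M^I)+\sum_{\emptyset\ne A\subsetneq I}Q\big(R^A,f^{I\setminus A}+M^{I\setminus A}\big).$$

We induct on $|I|$, starting from (3). The source terms are neutral. By induction their $q$-norms are at most $Ce^{-\alpha t}\|\mu\|_p\prod_{i\in I}\|h_i\|_p$. Duhamel's formula and Lemma 6, with $-\beta<\omega<-\alpha$, give the same bound for $R^I$. ∎

To work on all of $\mathcal P$, let $\chi(\mu)\in[0,1]$ be a smooth function of $\mu(\zeta)$, equal to $1$ near $0$ and compactly supported in $\{|\mu(\zeta)|<\delta\}$. Define the $\mathcal P$-valued maps
$$\hat S_t\mu=\chi S_t\mu+(1-\chi)M,\qquad\hat S_\infty\mu=\chi M_\mu+(1-\chi)M.$$
If $\Phi$ ranges over a tame family, then
$$\Phi\circ\hat S_t=\Phi\circ\hat S_\infty+e^{-\alpha t}\Phi^t,\tag{10}$$
where the first term is tame and depends only on $\mu(\zeta)$, and the family $\{\Phi^t\}_{t\ge0}$ is tame. Indeed, Proposition 7 applies to
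$$\Phi^t=\int_0^1D\Phi\big(\theta\hat S_t+(1-\theta)\hat S_\infty\big)\big[e^{\alpha t}(\hat S_t-\hat S_\infty)\big]\,d\theta.$$

The cutoff is harmless, because $\hat S_0\mu^N_t=\mu^N_t$ unless $\chi(\mu_0^N)\ne1$. This event is empty for data on $\mathbb S_N$. In case (I) it has probability at most $C\Lambda_pN^{-r}$ for every $r$, by the Marcinkiewicz–Zygmund inequality. In both situations, for all $m,q,r$,
$$\big(\mathbb E\|\Phi(\mu^N_t)-\Phi(\hat S_0\mu^N_t)\|_q^m\big)^{1/m}\le C\Lambda_pN^{-r}.\tag{11}$$

## 4. Proof of Theorem 1

Put $db_\mu=\frac12|v-w|\,d\sigma\,\mu(dv)\mu(dw)$ and $\Delta U=U(\mu+\xi/N)-U(\mu)$. The generator of $\mu^N_t$ is $\mathcal LU=N\int\Delta U\,db_\mu$, and $Q(\mu,\mu)=\int\xi\,db_\mu$. For an empirical measure $\mu$ and $\theta\in[0,1]$, the measure $\mu+\theta\xi/N$ lies in $\mathcal P$ for $b_\mu$-almost every collision, and
$$\|\mu+\theta\xi/N\|_p\le C\|\mu\|_p,\qquad\int\|\xi\|_p^j\,db_\mu\le C\|\mu\|_{pj+1}.\tag{12}$$
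For $U=\Phi\circ\hat S_{t-s}$, identity (8) gives
$$(\partial_s+\mathcal L)U=N\int\big(\Delta U-N^{-1}DU(\mu)[\xi]\big)\,db_\mu.\tag{13}$$
Dynkin's formula applies conditionally on the initial configuration, since velocities and rates are then bounded. Lemma 4 allows us to integrate it over the initial law.

In this section $\|\cdot\|$ means $\|\cdot\|_4$ if $k\le2$ and $\|\cdot\|_0$ otherwise. Constants do not depend on $k$. We prove
$$\|\mathbb E(\mu^N_t)^{\otimes k}-f_t^{\otimes k}\|\le Ck^2/N.\tag{14}$$
We may assume $k^2\le4N$. Comparing sampling with and without replacement gives $\|F^N_k(t)-\mathbb E(\mu^N_t)^{\otimes k}\|_0\le k^2/N$. So (14) implies the first assertion of the theorem.

### 4.1 The dynamical error

Let $\Psi_t(\mu)=(\hat S_t\mu)^{\otimes k}$. Probability measures have total variation norm one. Proposition 7 and the Leibniz rule therefore give
$$\|D^j\Psi_t(\mu)[h_1,\dots,h_j]\|\le Ck^j\|\mu\|_p\prod_i\|h_i\|_p,\qquad1\le j\le3,\tag{15}$$
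with an additional factor $e^{-\alpha t}$ when the $h_i$ are neutral.

Since $\xi$ is neutral, the norm of (13) with $U=\Psi_{t-s}$ is at most $Ck^2N^{-1}e^{-\alpha(t-s)}\|\mu\|_p$. Integrate in $s$ and use Lemma 4 and (11), which is uniform in $k$ for this norm. We obtain
$$\|\mathbb E(\mu^N_t)^{\otimes k}-\mathbb E\Psi_t(\mu^N_0)\|\le C\Lambda_p\,k^2/N\tag{16}$$
in case (I) and for every initial law on $\mathbb S_N$.

This proves (14) in case (D). In the other cases, write $\Psi=\Psi_t$. It remains to show that $\|\mathbb E\Psi(\mu_0^N)-\Psi(f_0)\|\le Ck^2/N$. Put $v_i=v_i(0)$ and $\eta_i=\delta_{v_i}-f_0$.

### 4.2 Independent data

The measures $\rho_i=f_0+N^{-1}\sum_{j\le i}\eta_j$ form a $\mathcal P$-valued martingale from $f_0$ to $\mu^N_0$. In the Taylor expansion of $\Psi(\rho_i)-\Psi(\rho_{i-1})$, the linear term has mean zero. By (15), the remainder has expected norm at most $C\Lambda_pk^2N^{-2}$. Summing over $i$ proves (14).

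### 4.3 Conditioned data

Here constants depend on $f_0$. Let $\varphi(y)=f_0(e^{\mathrm iy\cdot\zeta})$ for $y\in\mathbb R^4$. Up to a phase, this is a free Schrödinger wave with $L^2$ data, so $\varphi\in L^{10/3}(\mathbb R^4)$ by Strichartz's inequality [St].

Being uniformly continuous, $\varphi$ vanishes at infinity. Hence $\sup|\varphi|<1$ outside each neighbourhood of $0$. Also $\zeta$ is centred with nondegenerate covariance. Expanding at $0$, as in the local central limit theorem, gives for $n\ge4$ and large $N$
$$\int|\varphi|^n(1\wedge|y|)^s\,dy\le Cn^{-2-s/2},\qquad\int\varphi^N\,dy\ge cN^{-2}.\tag{17}$$

Let $m=\lfloor N/2\rfloor$, and let $u_n$ be the continuous density of a sum of $n$ independent copies of $\zeta$. The $m$-particle marginal of the conditioned law is $f_0^{\otimes m}\,u_{N-m}(-\sum_{l\le m}\zeta(v_l))/u_N(0)$. By Fourier inversion, for $Z=Z(v_1,\dots,v_m)$,
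$$\mathbb EZ=\frac{\int\varphi^{N-m}\,\mathbb E_{\rm iid}\big[Ze^{\mathrm iy\cdot\sum_{l\le m}\zeta(v_l)}\big]dy}{\int\varphi^N\,dy}.$$
Put $h_y=\mathbb E_{\rm iid}[\eta_1e^{\mathrm iy\cdot\zeta(v_1)}]=(e^{\mathrm iy\cdot\zeta}-\varphi(y))f_0$. Then $\|h_y\|_p\le C(1\wedge|y|)$. With (17), this has three consequences.

1. $F^N_m(0)\le Cf_0^{\otimes m}$. In particular $\Lambda_p\le C$.
2. Let $i_1,\dots,i_s\le m$ be distinct. Let $B$ be a multilinear map given by a kernel, with operator norm $\|B\|$ relative to $\|\cdot\|_p$, depending only on the other velocities among $v_1,\dots,v_m$. Then
$$\|\mathbb EB[\eta_{i_1},\dots,\eta_{i_s}]\|\le CN^{-s/2}\,\mathbb E_{\rm iid}\|B\|.$$
3. $\|\mathbb E\eta_1\|_p\le C/N$. Indeed, $\mathbb E\eta_1=\operatorname{Re}\int\varphi^{N-1}h_y\,dy\big/\int\varphi^Ndy$, while
$$\|\operatorname{Re}h_y\|_p\le C(1\wedge|y|)^2,\qquad|\operatorname{Im}\varphi^{N-1}|\le CN|\varphi|^{N-2}(1\wedge|y|)^3.$$

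Now set $\rho_i=f_0+m^{-1}\sum_{j\le i}\eta_j$. Expand each $\Psi(\rho_i)-\Psi(\rho_{i-1})$ to first order. Then telescope $D\Psi(\rho_{i-1})-D\Psi(f_0)$ in the same way. Up to a remainder of expected norm $O(k^2/N)$, the difference $\Psi(\rho_m)-\Psi(f_0)$ equals
$$\frac1m\sum_{i\le m}D\Psi(f_0)[\eta_i]+\frac1{m^2}\sum_{j<i\le m}D^2\Psi(\rho_{j-1})[\eta_j,\eta_i]+\frac1{m^3}\sum_{j<i\le m}\int_0^1(1-\theta)D^3\Psi\big(\rho_{j-1}+\tfrac\theta m\eta_j\big)[\eta_j,\eta_j,\eta_i]\,d\theta.$$
The three expectations are $O(k/N)$, $O(k^2/N)$ and $O(k^3N^{-3/2})$. This follows from item 3, from item 2 with $s=2$, and from item 2 with $s=1$, respectively. All three are $O(k^2/N)$.

Finally, by exchangeability, $\mathbb E[\rho_m\mid\mu^N_0,v_1,\dots,v_i]$, $0\le i\le m$, is a $\mathcal P$-valued martingale from $\mu^N_0$ to $\rho_m$. Its increments are
$$\frac{N-m}{m(N-i)}\Big(\delta_{v_i}-\frac1{N-i+1}\sum_{j\ge i}\delta_{v_j}\Big).$$
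The argument of §4.2 gives $\|\mathbb E\Psi(\rho_m)-\mathbb E\Psi(\mu^N_0)\|\le Ck^2/N$. This proves (14) in case (K).

### 4.4 The Wasserstein bound

We use the standard dyadic argument, as in [No]. Let $\eta=\mu^N_t-f_t$. By (14) with $k=1,2$, we have $\|\mathbb E\,\eta\otimes\eta\|_4\le C/N$.

Let $X_\ell=\sum_A\langle x_A\rangle^2|\eta(A)|$, where $A$ runs over the dyadic cubes of side $2^{-\ell}$ and $x_A$ is the centre of $A$. Approximating test functions by their values at the centres gives
$$W(\mu^N_t,f_t)\le C2^{-L}\|\eta\|_2+C\sum_{\ell=0}^L2^{-\ell}X_\ell.$$
By the Cauchy–Schwarz inequality,
$$\mathbb EX_\ell^2\le\sum_A\langle x_A\rangle^{-4}\sum_A\langle x_A\rangle^8\,\mathbb E\,\eta(A)^2\le C2^{3\ell}/N.$$
Thus $\|W(\mu_t^N,f_t)\|_{L^2}\le C(2^{-L}+2^{L/2}N^{-1/2})$. Taking $2^L\asymp N^{1/3}$ completes the proof of Theorem 1. ∎

## 5. The cumulant hierarchy

For random measures $X_1,\dots,X_n$, define
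$$\kappa[X_1,\dots,X_n]=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{B\in\pi}\mathbb E\bigotimes_{a\in B}X_a,$$
with each $X_a$ kept in its own variables. Multilinear identities for scalar cumulants carry over, by testing on product sets. For $n\ge2$, adding a constant to an argument does not change $\kappa$. Hölder's inequality gives
$$\|\kappa[X_1,\dots,X_n]\|_q\le C\prod_a(\mathbb E\|X_a\|_q^n)^{1/n}.\tag{18}$$
We write $\kappa_s$ for the cumulant of functionals evaluated at $\mu^N_s$.

### 5.1 Initial cumulants

The next lemma is a measure-valued form of a classical estimate for smooth statistics; compare [BD].

**Lemma 8.** In case (I), for $\Psi_a$ in a tame family and $0\le r\le n-1$,
$$\|\kappa_0[\Psi_1,\dots,\Psi_n]\|_q\le C\Lambda_pN^{-r}.$$

*Proof.* In this proof, tame bounds and error terms may carry a factor $\Lambda_p$. Let $\rho_i$ be as in §4.2, and put $K_i=\kappa[\Psi_1(\rho_i),\dots,\Psi_n(\rho_i)]$. We prove the bound for every $K_i$ by induction on $r$, simultaneously for all $n,q$ and all tame families. The case $r=0$ follows from (18).

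Let $r\ge1$, so that $K_0=0$. The law of total cumulance [Br] states that
$$K_i=\sum_\pi\kappa[(Y_B)_{B\in\pi}],\qquad Y_B=\kappa\big[(\Psi_a(\rho_i))_{a\in B}\mid v_1,\dots,v_{i-1}\big].$$
Expand in $\eta_i/N$, which has conditional mean zero. This gives
$$Y_B=\mathbf 1_{B=\{a\}}\Psi_a(\rho_{i-1})+\sum_{\ell=\max(2,|B|)}^{r}N^{-\ell}Y_{B,\ell}(\rho_{i-1})+O(N^{-r-1}),$$
where the first term is present only for singletons and the error bound holds in every $L^m(\mathbb P)$. The $Y_{B,\ell}(\rho)$ are finite linear combinations of cumulants, with respect to $v_i$, of derivatives $D^j\Psi_a(\rho)[\eta_i,\dots,\eta_i]$. So they are tame.

Up to $O(N^{-r-1})$, the difference $K_i-K_{i-1}$ is therefore a finite sum of terms, each equal to $N^{-L}$ times a cumulant of $n'$ tame functionals of $\rho_{i-1}$. In each term $L\ge2$. Moreover $L\ge n-n'+1$, because a block with $|B|\ge2$ contributes at least $|B|$ to $L$.

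If $L\ge r+1$, use (18). Otherwise use the induction hypothesis with $r'=r+1-L$, which satisfies $r'<r$ and $r'\le n'-1$. In both cases the term is $O(N^{-r-1})$. Summing over $i\le N$ finishes the induction. ∎

### 5.2 The evolution equation

Fix $t$, take $\Phi_1,\dots,\Phi_n$ in a tame family, and put $U_a=\Phi_a\circ\hat S_{t-s}$. Define
$$\Gamma_{\{a\}}=(\partial_s+\mathcal L)U_a,\qquad\Gamma_J=N\int\bigotimes_{a\in J}\Delta U_a\,db_\mu\quad(|J|\ge2).$$
Then
$$\frac d{ds}\kappa_s[U_1,\dots,U_n]=\sum_{\emptyset\ne J\subset[n]}\kappa_s\big[\Gamma_J,(U_a)_{a\notin J}\big].\tag{19}$$
This is the Wick-form hierarchy of [LV], applied to our observables.

To verify it, take the $U_a$ scalar and use formal variables with $z_a^2=0$. Writing $z^J=\prod_{a\in J}z_a$, we have $(\partial_s+\mathcal L)e^{z\cdot U}=e^{z\cdot U}\sum_{J\ne\emptyset}z^J\Gamma_J$. Hence
$$\partial_s\log\mathbb Ee^{z\cdot U}=\sum_{J\ne\emptyset}z^J\,\frac{\mathbb E[\Gamma_Je^{z\cdot U}]}{\mathbb Ee^{z\cdot U}}.$$
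The coefficient of $z^{[n]}$ is (19).

Collisions preserve $\mu(\zeta)$, so (10) gives $\Delta U_a=e^{-\alpha(t-s)}\Delta\Phi_a^{t-s}$. Taylor's formula, (12) and the cancellation in (13) yield, for every $r\ge1$,
$$\Gamma_J=e^{-|J|\alpha(t-s)}\Big(\sum_{\ell=\max(1,|J|-1)}^{r-1}N^{-\ell}\,\Gamma_{J,\ell}+N^{-r}E_J\Big).\tag{20}$$
Here $\|E_J(\mu)\|_q\le C\|\mu\|_p$ on empirical measures, and
$$\Gamma_{J,\ell}(\mu)=\sum_{\substack{j_a\ge1\\ \sum_{a\in J}j_a=\ell+1}}\int\bigotimes_{a\in J}\frac{D^{j_a}\Phi_a^{t-s}(\mu)[\xi,\dots,\xi]}{j_a!}\,db_\mu.$$
The $\Gamma_{J,\ell}$ do not depend on $N$. Since $b_\mu$ is quadratic in $\mu$, they form a tame family as $s$ and $t$ vary. Thus the hierarchy closes on tame functionals, to any order in $1/N$.

**Proposition 9.** Put $\varepsilon(t)=0$ in cases (I) and (D), and $\varepsilon(t)=e^{-\lambda t}$ for a general law on $\mathbb S_N$. For $0\le r\le n-1$,
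$$\|\kappa_t[\Phi_1,\dots,\Phi_n]\|_q\le C\Lambda_p\big(N^{-r}+\varepsilon(t)^n\big).$$

*Proof.* We induct on $r$, simultaneously for all $n,q$ and all tame families. The case $r=0$ follows from (18) and Lemma 4. Let $r\ge1$ and integrate (19) over $[0,t]$. By (11), the value at $s=t$ is $\kappa_t[\Phi_1,\dots,\Phi_n]+O(\Lambda_pN^{-r})$.

The value at $s=0$ vanishes in case (D), and is bounded by Lemma 8 in case (I). On $\mathbb S_N$ the first term of (10) is constant, so this value equals $e^{-n\alpha t}\kappa_0[\Phi_1^t,\dots,\Phi_n^t]=O(\Lambda_pe^{-n\alpha t})$.

By (18), the remainders $E_J$ contribute $O(\Lambda_pN^{-r})$ after integration. Every other term has the form
$$e^{-|J|\alpha(t-s)}N^{-\ell}\,\kappa_s\big[\Gamma_{J,\ell},(U_a)_{a\notin J}\big].\tag{21}$$
This cumulant has order $n'=n-|J|+1$. Since $\max(1,|J|-1)\le\ell\le r-1$, we have $1\le r-\ell<r$ and $r-\ell\le n'-1$. So the induction hypothesis applies with $r-\ell$.

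In cases (I) and (D), it bounds (21) by $C\Lambda_pN^{-r}e^{-\alpha(t-s)}$, whose integral is $O(\Lambda_pN^{-r})$.

For a general law on $\mathbb S_N$, we may first replace each $U_a$ by $e^{-\alpha(t-s)}\Phi^{t-s}_a$, because $n'\ge2$. Then (21) is bounded by
$$C\Lambda_p\,e^{-n\alpha(t-s)}\big(N^{-r}+N^{-\ell}\varepsilon(s)^{n'}\big).$$
Since $\ell+n'\ge n$, we have $N^{-\ell}\varepsilon(s)^{n'}\le N^{-n}+\varepsilon(s)^n$. Integrating and using $\alpha>\lambda$ completes the induction. ∎

### 5.3 Proof of Theorems 2 and 3(a)

Write $\varepsilon=\varepsilon(t)$ and $\tau_d=N^{1-d}+\varepsilon^d$. Since $\max(N^{-1},\varepsilon)^d\le\tau_d$,
$$\tau_{d_1}\tau_{d_2}\le4\tau_d\quad(d_1+d_2\ge d+1),\qquad N^{d-n}\tau_d\le2\tau_n\quad(d\le n).\tag{22}$$
Following [LV], we grade cumulants by the number of distinct labels. We claim that if $i_1,\dots,i_n$ take $d$ distinct values, then
$$\|\kappa[\delta_{v_{i_1}(t)},\dots,\delta_{v_{i_n}(t)}]\|_q\le C\Lambda_p\tau_d.\tag{23}$$
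We induct on $n$. The case $n=1$ is Lemma 4.

Suppose $d<n$, say $i_1=i_2$. Apply to the first two arguments the product formula [LS]
$$\kappa[X,Y,Z_I]=\kappa[X\otimes Y,Z_I]-\sum_{A\subset I}\kappa[X,Z_A]\otimes\kappa[Y,Z_{I\setminus A}].$$
The first term is the image under $v\mapsto(v,v)$ of a cumulant of order $n-1$ with $d$ labels. The induction hypothesis with weight $2q$ bounds it. In each product the two factors share the label $i_1$, so their numbers of labels add up to at least $d+1$. Now use (22).

For $d=n$, multilinearity, the case just treated and (22) give
$$\kappa[\mu^N_t,\dots,\mu^N_t]=\frac{N!}{(N-n)!\,N^n}\,G^N_n(t)+O(\Lambda_p\tau_n).$$
The prefactor is at least $n!/n^n$. The left side is $O(\Lambda_p\tau_n)$ by Proposition 9, with $\Phi_a(\mu)=\mu$ and $r=n-1$. This proves (23), and with it Theorem 2.

For Theorem 3, all three bounds are trivial when $t\le1$. For $t\ge1$, restart the process at time $1$. Lemma 4 gives $\mathbb E\|\mu_1^N\|_p\le C$ for every initial law on $\mathbb S_N$, so (23) proves (a). ∎

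### 5.4 Proof of Theorem 3(b) and (c)

As above, we may assume $\Lambda_p\le C$ for each $p$. By (B2),
$$\|(S_t\mu_0^N)^{\otimes k}-M^{\otimes k}\|_0\le Cke^{-\lambda_*t}.$$
Together with (16), this gives (b).

For (c), let $d_t(\Phi)$ be the difference between $\mathbb E\Phi(\mu^N_t)$ and its value under $\gamma^N$. Being stationary, $\gamma^N$ also has bounded moments by Lemma 4. Equations (19) and (20) with $n=1$, together with (10), give
$$d_t(\Phi)=e^{-\alpha t}d_0(\Phi^t)+\sum_{\ell=1}^{r-1}N^{-\ell}\int_0^te^{-\alpha(t-s)}d_s(\Gamma_{\{1\},\ell})\,ds+O(N^{-r}).$$
Induction on $r$, starting from the trivial case $r=0$, shows that $\|d_t(\Phi)\|_q\le C(e^{-\lambda t}+N^{-r})$ for every tame family.

It remains to note that $F^N_k(t)=\mathbb E\Phi_N(\mu^N_t)$, where $\Phi_N$ is the average of $\delta_{v_{i_1}}\otimes\dots\otimes\delta_{v_{i_k}}$ over distinct labels. By inclusion–exclusion, $\Phi_N(\mu)$ is a linear combination of images of $\mu^{\otimes j}$, $j\le k$, under diagonal maps. The coefficients are bounded in $N\ge k$, so $\{\Phi_N\}$ is tame. ∎

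## 6. Optimality

**Proposition 10.** In case (I) with $f_0=\frac12(\delta_u+\delta_{-u})$ and $|u|^2=3$, for $2\le k,n\le N$,
$$\|F^N_k(1)-f_1^{\otimes k}\|_0\ge c\min(1,k^2/N),\qquad\|G^N_n(1)\|_0\ge c_nN^{1-n}.$$
Moreover, for all the data in Theorem 1, $\sup_t\mathbb EW(\mu^N_t,f_t)\ge cN^{-1/3}$.

*Proof.* In the example, $\sum|v_i|^2=3N$. A particle with velocity $v$ therefore collides at total rate at most $|v|+\sqrt3$.

*Marginals.* Let $A_{ij}$ be the event that $v_i(0)=-v_j(0)$ and that, during $[0,1]$, these two particles collide once with each other and with no other particle. Then $\mathbb P(A_{ij})\ge c/N$. The events for two distinct overlapping pairs are disjoint. For disjoint pairs, their intersection has probability at most $C/N^2$. The second moment method gives
$$\mathbb P\Big(\bigcup_{i<j\le k}A_{ij}\Big)\ge c\min(1,k^2/N).$$
On this union, almost surely $v_i(1)=-v_j(1)\notin\{\pm u\}$ for some $i<j\le k$. The gain part of $Q$ has no atoms, so $f_1$ has no atoms outside $\{\pm u\}$. This set of configurations is therefore null for $f_1^{\otimes k}$.

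*Cumulants.* Let $\mathcal A$ be the countable set of all atoms of the laws of $\sum_{i\in B}v_i(1)$, for $\emptyset\ne B\subsetneq[n]$. Let $H$ be the set of configurations with $\sum_{i\le n}v_i=(n-2)u$ and with none of these partial sums in $\mathcal A$. Every product of two or more marginals gives $H$ mass zero. Hence $\|G^N_n(1)\|_0\ge F^N_n(1)(H)$.

Consider the event that $v_1(0)=-u$, that $v_2(0)=\dots=v_n(0)=u$, and that the only collisions of these particles in $[0,1]$ are $(1,2),\dots,(1,n)$, in this order. Restricting to nearly grazing collisions, which keep $|v_1+u|\le1$, shows that it has probability at least $c_nN^{1-n}$.

On this event the total momentum of the $n$ particles is $(n-2)u$. Each partial sum takes its final value at a collision between $B$ and its complement, and almost surely no such collision produces a value in $\mathcal A$. So the configuration at time $1$ lies in $H$.

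*Wasserstein distance.* Since $M$ has a bounded density, every probability measure on $N$ points is at $W_1$-distance at least $cN^{-1/3}$ from $M$. By (B2), $W_1(f_t,M)\to0$ as $t\to\infty$. ∎
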